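\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\Ext}{\operatorname{Ext}}

\title{Isometric embedding using tuned hyperbolic belts:\\ the case of non-convex spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Weyl's embedding problem for metrics on the two-sphere whose Gauss curvature changes sign. We prove that Weyl's openness theorem remains true, in the sense of measure, near non-convex surfaces of revolution: after an arbitrary small perturbation, most metrics of a suitable finite dimensional family are induced by smooth embeddings in $\R^3$. No symmetry is required of the perturbation. Consequently, the embeddable metrics with curvature of both signs do not form a negligible set. The equation is elliptic where the curvature is positive and hyperbolic where it is negative. It is solved by tuning the thickness of each hyperbolic belt.
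\end{abstract}

\section{Introduction}

Call a smooth metric on the sphere $\Sp$ \emph{embeddable} if it is induced by a $C^\infty$ embedding in $\R^3$. Weyl~\cite{Weyl} asked whether every metric of positive Gauss curvature $K$ is embeddable, and proposed a continuity method. Its first half is an openness theorem: every small perturbation of the metric of an ovaloid is embeddable. The problem was solved by Nirenberg~\cite{Nir} and Pogorelov~\cite{Pog}. For $K\ge0$, embeddings of class $C^{1,1}$ were obtained by Guan and Li~\cite{GL} and by Hong and Zuily~\cite{HZ}.

Much less is known when $K$ changes sign; see the monograph~\cite{HH}. If $dK\neq0$ on the zero set of $K$, isometric embeddings exist near a point of this set, by Lin~\cite{Lin}, and along an arc of it, by Dong~\cite{Dong}. For closed surfaces, Han and Lin~\cite{HL} treated tori of a special form, subject to compatibility conditions. On the negative side, some metrics on $\Sp$ have no $C^2$ isometric immersion in $\R^3$~\cite{GR}. Recent preprints give a smooth metric with no smooth local isometric immersion in $\R^3$~\cite{OAI1}, smooth isometric immersions of all closed surfaces in $\R^4$~\cite{OAI2}, and non-congruent isometric tight surfaces~\cite{GQRZ}.

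These works leave a basic question open: \emph{does the openness theorem have a counterpart for closed surfaces whose curvature changes sign?} To our knowledge, no such surface was known whose metric can be perturbed freely, even up to finitely many conditions, without ceasing to be embeddable. Nor was it known whether the embeddable metrics with curvature of both signs form a negligible set. We answer both questions.

Let us describe the equation. If an embedding $X$ induces the metric $g$, then $\rho=|X|^2/2$ solves Darboux's equation
\begin{equation}\label{darboux}
\det{}_g(g-\nabla^2\rho)=K\,(2\rho-|\nabla\rho|^2)\quad\mbox{on }\Sp .
\end{equation}
Two features make \eqref{darboux} difficult. It is elliptic where $K>0$ and hyperbolic where $K<0$. Moreover, a hyperbolic region of a closed surface receives conditions from all sides, so that there is no initial value problem to solve. The resulting resonances are already visible in Cohn-Vossen's infinitesimally non-rigid surfaces of revolution~\cite{CV}.

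Our starting point is an idea of Bonnetier and Nguyen~\cite{BN}. Suppose that $\partial_y^2\phi=\partial_\theta^2\phi$ in a layer $0<y<\ell$, with $\phi$ periodic in $\theta$. If $y$ is read as time, crossing the layer rotates the Cauchy data of the $n$-th Fourier mode by the angle $n\ell$. The effect of the layer on all the modes is thus governed by a single number, its thickness. They observed that a problem with such a layer between two elliptic regions, although ill-posed in general, becomes well-posed when the thickness is tuned. They took $\ell\in2\pi\mathbb N$ and obtained a superlens.

A negatively curved belt on a surface of revolution is a layer of this kind. In suitable coordinates the belt is $|y|\le1$, and the linearization of \eqref{darboux} acts on the $n$-th mode by
\[
-\partial_y^2+n^2\sigma^2(y^2-1)+V(y).
\]
Here $\sigma$ is the thickness. The eigenvalues near zero are
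\begin{equation}\label{divisors}
n\sigma(2j+1-n\sigma)+v+O(1/n),\qquad j\in\mathbb N,
\end{equation}
where $v$ is an average of $V$. The exact analogue of the choice in~\cite{BN} is $\sigma\in2\mathbb N$. It keeps \eqref{divisors} far from zero for large $n$, and it means that every asymptotic line closes up after crossing the belt twice. For a nonlinear problem this is too fragile, since preserving it under perturbation imposes infinitely many conditions. We tune $(\sigma,v)$ to Diophantine values instead. Preserving these costs only two conditions for each belt, and almost every value is allowed.

To state the result, write $u=x_3/(x_1^2+x_2^2)^{1/2}$ for $x\in\Sp$, and let $\theta$ be the longitude. A smooth surface of revolution which is a radial graph over $\Sp$ has the form
\begin{equation}\label{XR}
X=\frac{(\cos\theta,\sin\theta,u)}{R(u)},\qquad R>0 .
\end{equation}
Set $q=R-uR'$. We call $X$ \emph{admissible} if
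\begin{itemize}
\item $q>0$, that is, the meridian is a graph over the axis;
\item $K>0$ at the poles, and $dK\ne0$ wherever $K=0$.
\end{itemize}
The components of $\{K\le0\}$ are the \emph{belts}. For example, the dumbbell $X(x)=x/(3-2x_3^2)$ is admissible and has one belt. Throughout the paper, $h$ denotes a smooth symmetric $2$-tensor on $\Sp$, smallness refers to the $C^\infty$ topology, and $|\cdot|$ applied to a set is Lebesgue outer measure.

\begin{theorem}\label{main}
Let $X_*$ be an admissible surface with $N\ge1$ belts. Every neighborhood of $X_*$ contains a smooth family $(X_p)_{p\in P}$ of admissible surfaces, indexed by an open ball $P\subset\R^{2N}$, whose metrics $g_p$ have the following properties.
\begin{enumerate}
\item[(i)] For almost every $p\in P$ there is a smooth map $h\mapsto\lambda(h)\in P$, defined for all small $h$, such that $\lambda(0)=p$ and $g_{\lambda(h)}+h$ is embeddable.
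\item[(ii)] We have
\[
\lim_{h\to0}\big|\{p\in P:\ g_p+h\mbox{ is not embeddable}\}\big|=0 .
\]
\end{enumerate}
\end{theorem}

In an infinite dimensional space the usual notion of a negligible set is that of a Haar null, or shy, set: all its translates are null for some fixed Borel probability measure~\cite{HSY}.

\begin{corollary}\label{cor}
The set of embeddable metrics on $\Sp$ whose curvature takes both signs is not Haar null in the space of smooth symmetric $2$-tensors.
\end{corollary}

The theorem is perturbative. It does not characterize the embeddable metrics, and we do not claim that the exceptional set in (ii) is empty. Besides~\cite{BN}, the proof uses several known devices. Diophantine conditions for a hyperbolic boundary value problem go back to Bourgin and Duffin~\cite{BD}. Auxiliary parameters that freeze frequencies are used as in Moser~\cite{Moser}. Straightening the characteristics and then removing lower order terms follows Iooss, Plotnikov and Toland~\cite{IPT}. The term $v$ in \eqref{divisors} is an instance of Weinstein's averaging~\cite{Wei}.

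Here is the plan. Section~\ref{s2} deals with the linearized equation near a tuned surface. In Section~\ref{s3} we prove (i) and (ii) for every \emph{tunable} family, and deduce Corollary~\ref{cor}. Tunable families are constructed in Section~\ref{s4}, which completes the proof of Theorem~\ref{main}.

\section{Tuned belts and the linearized equation}\label{s2}

We first give two lemmas, on Darboux's equation and on a transport equation. We then study the linearized operator on a surface of revolution, and finally its perturbations.

The word \emph{tame} is used as in Hamilton~\cite{Ham}. Nonlinear differential operators, and composition and inversion of diffeomorphisms, are smooth tame maps. If a smooth tame family of linear maps has a continuous tame family of inverses, then the latter is smooth tame~\cite[Part II]{Ham}.

\subsection{Two preliminary lemmas}

Let $g$ be a metric on $\Sp$, and let $\rho$ be a function with $W:=2\rho-|\nabla\rho|^2>0$. Set $B=g-\nabla^2\rho$ and $B^*=(\operatorname{tr}B)g-B$, and define the density
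\[
F(\rho,g)=W^{-3/2}\,(\det{}_gB-KW)\,dA_g .
\]
The area form of the round sphere is denoted by $dA$.

\begin{lemma}\label{l1}
(a) The derivative $L=L(\rho,g)$ of $F$ with respect to $\rho$ is symmetric:
\begin{equation}\label{form}
\int\psi\,L\phi=\int W^{-3/2}\Big(B^*(\nabla\phi,\nabla\psi)-\Big(\frac{3\det_gB}{W}-K\Big)\phi\psi\Big)dA_g .
\end{equation}
(b) Let $X_0(x)=|X_0(x)|\,x$ be a radial graph with metric $g_0$, and let $\rho_0=|X_0|^2/2$. Then $F(\rho_0,g_0)=0$. If $(\rho,g)$ is close to $(\rho_0,g_0)$ and $F(\rho,g)=\mu\cdot X_0\,dA$ for some $\mu\in\R^3$, then $\mu=0$ and $g$ is embeddable.
\end{lemma}

\begin{proof}
(a) Put $b=3\det_gB/W-K$. Differentiation gives
\[
L\phi=-W^{-3/2}\big(B^*:\nabla^2\phi+b\,(\phi-\nabla\rho\cdot\nabla\phi)\big)dA_g .
\]
We have $\dive B^*=K\nabla\rho$ by the Ricci identity, $\nabla W=2B\nabla\rho$, and $B^*B=(\det_gB)\,\mathrm{Id}$. Hence $\dive(W^{-3/2}B^*)=-W^{-3/2}b\,\nabla\rho$, and \eqref{form} follows.

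(b) Set $r=\sqrt{2\rho}$. Since $W>0$, the tensor $\hat g=(g-dr^2)/r^2$ is a metric. Let $\hat K$ be its curvature. In the cone $((0,\infty)\times\Sp,\,dr^2+r^2\hat g)$, the graph of $r$ has induced metric $g$. Let $\nu$ be its unit normal and $\mathrm{II}$ its second fundamental form. The Hessian of $r^2/2$ in the cone is the cone metric, so $W=r^2\langle\nu,\partial_r\rangle^2$ and $B=\pm\sqrt W\,\mathrm{II}$. The sectional curvature of the plane $\nu^\perp$ is $(\hat K-1)\langle\nu,\partial_r\rangle^2/r^2$. The Gauss equation therefore reads
\begin{equation}\label{Khat}
\hat K-1=-4\rho^2W^{-2}(\det{}_gB-KW).
\end{equation}
For $(\rho_0,g_0)$ the metric $\hat g$ is the round one, so $F(\rho_0,g_0)=0$.

If $F=\mu\cdot X_0\,dA$, then \eqref{Khat} gives $\hat K-1=-\varpi\,\mu\cdot x$, where the positive function $\varpi$ depends continuously on $(\rho,g)$. The conformal Killing fields of $\hat g$ form the kernel of an elliptic operator, and this kernel always has dimension six. Hence there are such fields $\xi_1,\xi_2,\xi_3$ close to the round gradients of $x_1,x_2,x_3$. The Kazdan--Warner identity~\cite{KW} states that $\int\xi_i(\hat K)\,dA_{\hat g}=0$. Integrating by parts,
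\[
\sum_j\mu_j\int\varpi\,x_j\,\dive_{\hat g}\xi_i\,dA_{\hat g}=0,\qquad i=1,2,3 .
\]
Since $\dive_{\hat g}\xi_i$ is close to $-2x_i$, the matrix of this system is close to a fixed negative definite matrix. Thus $\mu=0$ and $\hat K\equiv1$. If $\Omega$ is an isometry of $(\Sp,\hat g)$ onto the unit sphere, then $r\Omega$ is an embedding, and it induces $dr^2+r^2\hat g=g$.
\end{proof}

The second lemma concerns the model belt $Z=[-1,1]\times\R/2\pi\Z$, with coordinates $(y,\theta)$. For $\sigma>0$ and a function $f$ on $Z$, set
\[
\kappa(y)=\sigma^2(y^2-1),\qquad [f]=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}f(-\cos t,\theta)\,dt\,d\theta .
\]
Let $Y=Y^1\partial_y+Y^2\partial_\theta$ be a vector field on $Z$, not necessarily tangent to $\partial Z$. The Lie derivative of the symbol $\eta^2+\kappa\xi^2$ along $Y$ is
\begin{equation}\label{lie}
\dot\alpha\,\xi^2+2\dot\beta\,\eta\xi-2\,\partial_yY^1\,(\eta^2+\kappa\xi^2),
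\end{equation}
where
\[
(\dot\alpha,\dot\beta)=\cK Y:=\big(\kappa'Y^1+2\kappa(\partial_yY^1-\partial_\theta Y^2),\ -\partial_yY^2-\kappa\,\partial_\theta Y^1\big).
\]

\begin{lemma}\label{l2}
Assume that
\begin{equation}\label{T1}
\operatorname{dist}(n\sigma,\Z)\ge n^{-2}\quad\mbox{for all large }n .
\end{equation}
Then $\cK$ is a tame isomorphism from $\{Y:[Y^2]=0\}$ onto $\{(\dot\alpha,\dot\beta):[\dot\alpha]=0\}$. Its inverse commutes with rotations.
\end{lemma}

\begin{proof}
The map $(f_0,f_1)\mapsto f_0(-\cos t,\theta)+f_1(-\cos t,\theta)\sin t$ is a tame isomorphism from $C^\infty(Z)^2$ onto the smooth functions on the torus, as one sees by expanding in Chebyshev polynomials. The image of $(f_0,f_1)$ has mean $[f_0]$. With $y=-\cos t$ and $\kappa=-\sigma^2\sin^2t$, a direct computation gives
\[
\dot\alpha+2\sigma\dot\beta\sin t=-2\sigma\,(\partial_t-\sigma\sin^2t\;\partial_\theta)\,(Y^2+\sigma Y^1\sin t).
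\]
In the variables $t$ and $\theta'=\theta-\frac\sigma4\sin2t$, the vector field on the right is $\partial_t-\frac\sigma2\partial_{\theta'}$. By \eqref{T1} it has a tame inverse on functions of mean zero.
\end{proof}

\subsection{The model problem: surfaces of revolution}\label{s22}

Let $X$ be admissible, with metric $g$ and $\rho=|X|^2/2$. The vector $\mathbf n=(q\cos\theta,q\sin\theta,R')$ satisfies $\mathbf n\cdot X=1$ and $\mathbf n\cdot dX=0$. It follows that
\[
W=|\mathbf n|^{-2},\quad B=\frac{R''du^2+q\,d\theta^2}{R|\mathbf n|^2},\quad dA_g=\frac{|\mathbf n|}{R^3}\,du\,d\theta,\quad K=\frac{qR''R^4}{|\mathbf n|^4}.
\]
Inserting this in \eqref{form} and using $q'=-uR''$, we obtain
\begin{equation}\label{Lrev}
L\phi=R\,\big(-\partial_u\,q\,\partial_u-R''(\partial_\theta^2+1)\big)(R\phi)\,du\,d\theta .
\end{equation}
In particular, $L$ annihilates the three coordinates of $X$.

Each belt is an interval $u_-\le u\le u_+$ whose endpoints are simple zeros of $R''$. Define its \emph{thickness} $\sigma$ and a coordinate $y$ by
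\begin{equation}\label{sigma}
\sigma=\frac2\pi\int_{u_-}^{u_+}\Big(\frac{-R''}{q}\Big)^{1/2}du,\qquad \kappa(y)\,dy^2=\frac{R''}q\,du^2,\qquad y(u_\pm)=\pm1 .
\end{equation}
This is Langer's change of variable~\cite[Chapter 11]{Olver}. Since the zeros are simple, $y$ is a smooth increasing coordinate near the closed belt, and it depends smoothly on $R$. Fix pairwise disjoint \emph{bands} $\cB=\{|y|<1+\delta\}$ around the belts.

From now on $Z$ denotes the union of the belts. Each belt has its own $y$, $\sigma$, $\kappa$ and average $[\,\cdot\,]$. We omit the index, and every condition involving these objects is imposed on each belt.

We next normalize operators. Let $L$ be given by a symmetric form $\int a(d\phi,d\psi)+a_0\phi\psi$, with $a^{yy}>0$ near the closed bands, and let $\Phi$ be a diffeomorphism close to the identity. Set $m=((\Phi^*a)^{yy})^{\zeta/2}$, where $\zeta(y)$ is a fixed cutoff equal to $1$ on $\cB$. The substitution $\phi\mapsto(\phi/m)\circ\Phi^{-1}$ gives a symmetric form of the same type, with principal coefficient $m^{-2}\Phi^*a$. We identify it with an operator by means of a fixed rotation invariant measure equal to $dy\,d\theta$ on $\cB$. The norm of the corresponding space $L^2$ is written $\|\cdot\|$. We call this operator the \emph{normalization of $L$ by $\Phi$}. In $\cB$ it reads
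\begin{equation}\label{normal}
-\partial_y^2-\partial_y\beta\,\partial_\theta-\partial_\theta\beta\,\partial_y-\partial_\theta\alpha\,\partial_\theta+V ,
\end{equation}
and on $Z$ the functions $\alpha,\beta,V$ depend on $\Phi$ only through $\Phi|_Z$.

Let $L_0$ be the normalization of \eqref{Lrev} by the identity. It commutes with rotations. With $\tau=q\,dy/du$, we have in $\cB$
\begin{equation}\label{L0}
L_0=-\partial_y^2-\kappa\,\partial_\theta^2+V(y),\qquad V=\frac{(\sqrt\tau)_{yy}}{\sqrt\tau}-\kappa .
\end{equation}
Set $v=[V]$. Since $L_0$ is elliptic off $Z$, we can fix $M$ so large that $L_0+M(1-\partial_\theta^2)$ is elliptic and positive on the whole sphere.

We say that $X$ is \emph{nonresonant} if the smooth kernel of $L$ is spanned by the coordinates of $X$. We say that $X$ is \emph{tuned} if it is nonresonant, \eqref{T1} holds, and
\begin{equation}\label{T2}
|n\sigma(2j+1-n\sigma)+v|\ge n^{-1/2}\quad\mbox{for all large $n$ and all }j\ge0 .
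\end{equation}
Conditions \eqref{T1} and \eqref{T2} hold for almost every $(\sigma,v)$. Indeed, fix $v$ and a compact interval of values of $\sigma$. For given $n$, only $O(n)$ values of $j$ matter in \eqref{T2}, and each excludes a set of measure $O(n^{-5/2})$. Condition \eqref{T1} excludes a set of measure $O(n^{-2})$. The Borel--Cantelli lemma applies.

Let $\Pi$ be the orthogonal projection onto $\ker L_0$, and set
\[
T=L_0+\Pi,\qquad\Lambda=(1-\partial_\theta^2)^{1/2},\qquad d=\operatorname{dist}(\cdot,Z).
\]
A function has \emph{frequency} $n\ge0$ if $\partial_\theta^2\phi=-n^2\phi$. We will use the following estimate for smooth $\phi$:
\begin{equation}\label{weight}
\sum_{j\le2}\|d^{s+3}\nabla^j\phi\|\le C\big(\|d^sL_0\phi\|+\|d^s\phi\|\big),\qquad s=0,3 .
\end{equation}
To see it, cover a neighborhood of $\partial Z$ in $\Sp\setminus Z$, with bounded overlap, by rectangles of sides comparable to $d$ in $y$ and to $d^{3/2}$ in $\theta$. After rescaling to unit size, $d^2L_0$ is uniformly elliptic on each of them, with uniformly smooth coefficients. Summing the interior $H^2$ estimates, and using ordinary ellipticity away from $Z$, gives \eqref{weight}.

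\begin{proposition}\label{p1}
Assume that $X$ is tuned. Then $T$ is bijective on the smooth functions of each frequency, and for all smooth $\phi$,
\begin{equation}\label{base}
\|\Lambda^{-1/2}\phi\|+\|d^3\phi\|+\sum_{j\le2}\|d^6\nabla^j\phi\|\le C\|T\phi\| .
\end{equation}
\end{proposition}

\begin{proof}
At frequency $n$, the operator $T$ agrees with the self-adjoint elliptic operator $T-M(\partial_\theta^2+n^2)$. It is injective, hence bijective, and \eqref{base} holds with a constant depending on $n$. All the norms in \eqref{base} are rotation invariant. It therefore suffices to obtain a uniform constant for large $n$. For such $n$ we have $T=L_0$.

Extend $V$ from $\cB$ to an element of $C_c^\infty(\R)$. The operator $H_n=-\partial_y^2+n^2\kappa$ on $L^2(\R)$ has simple eigenvalues $E_j=n\sigma(2j+1-n\sigma)$, with real normalized eigenfunctions $\psi_j$. The gaps equal $2n\sigma$. Hence an eigenfunction of $H_n+V$ with eigenvalue in $[-1,1]$ is, up to a phase, $\psi_j+O(1/n)$ for some $j$ with $|E_j|\le C$. The eigenvalue is $E_j+\int V\psi_j^2+O(1/n)$.

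We claim that $\int V\psi_j^2=v+O(n^{-2})$. The equation $2\kappa Y'+\kappa'Y=V-v$ has a unique smooth solution near each of the points $y=\pm1$. The two solutions agree, because $\int_{-1}^1(V-v)(1-y^2)^{-1/2}dy=0$. After cutting off $Y$, we have
\[
V-v=2\kappa Y'+\kappa'Y+f_1,
\]
where $Y\in C_c^\infty(\R)$, and $f_1$ is bounded and vanishes near $[-1,1]$. Testing the equation of $\psi_j$ with $\chi^2\psi_j$, where $\chi$ vanishes near $[-1,1]$ and equals $1$ on the support of $f_1$, gives $\int f_1\psi_j^2=O(n^{-2})$. Moreover $(\psi_j^2)'''=4(n^2\kappa-E_j)(\psi_j^2)'+2n^2\kappa'\psi_j^2$, whence
\[
2n^2\int(2\kappa Y'+\kappa'Y)\psi_j^2=\int(Y'''+4E_jY')\psi_j^2=O(1).
\]
This proves the claim, and with it \eqref{divisors}. By \eqref{T2}, for large $n$,
\begin{equation}\label{osc}
\|(H_n+V)^{-1}\|\le2n^{1/2}.
\end{equation}

Now let $\phi$ have frequency $n$ and put $f=L_0\phi$. By \eqref{weight} with $s=0$,
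\begin{equation}\label{off}
n\|d^3\phi\|+n\|d^3\partial_y\phi\|_{L^2(\cB)}\le C(\|f\|+\|\phi\|).
\end{equation}
Let $\chi(y)$ be supported in $\cB$ and equal to $1$ near $Z$. We apply \eqref{osc} to $\chi\phi$, and use \eqref{off} for $[\partial_y^2,\chi]\phi$ and for $(1-\chi)\phi$. This gives
\[
\|\phi\|\le Cn^{1/2}\|f\|+Cn^{-1/2}\|\phi\| .
\]
Hence $\|\phi\|\le Cn^{1/2}\|f\|$ for large $n$. Then \eqref{off} gives $\|d^3\phi\|\le C\|f\|$, and \eqref{weight} with $s=3$ gives the rest of \eqref{base}.
\end{proof}

\subsection{Perturbations which preserve the tuning}

Consider operators $E=E'+c$, where $E'=-\dive(e\nabla\,\cdot\,)$, the symmetric tensor $e$ and the function $c$ are real and smooth, and
\begin{equation}\label{Econd}
e=0\ \mbox{ on }Z,\qquad[c]=0 .
\end{equation}
Write $|E|_k=\|(e,c)\|_{C^{k_0+k}}$, where $k_0$ is a large fixed integer. We also fix a tame linear extension operator $\Ext$ from $C^\infty(Z)$ to functions supported in a compact subset of $\cB$. Seeley's operator in the variable $y$ will do, and it commutes with rotations.

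\begin{proposition}\label{p2}
Assume that $X$ is tuned, that \eqref{Econd} holds, and that $|E|_0$ is small. Then $T+E$ is a bijection of $C^\infty(\Sp)$, and the solution of $(T+E)\phi=f$ satisfies, for every $k$,
\begin{equation}\label{tame}
\|\phi\|_{H^k}\le C_k\big(\|f\|_{H^{k+1}}+|E|_{k+1}\|f\|\big).
\end{equation}
\end{proposition}

\begin{proof}
Since $T^{-1}$ is unbounded on $L^2$, the term $c$ cannot be treated by a Neumann series. We first remove it by a conjugation.

\emph{Step 1.} By Lemma~\ref{l2}, there is a vector field $Y$ on $Z$ with $\cK Y=(Mc,0)$. Extend it by $\Ext$. By \eqref{lie},
\[
[L_0,Y]=Mc\,\partial_\theta^2+bL_0+E_2+E_1 .
\]
Here $b=2\partial_yY^1$, the operator $E_1$ has order one, and $E_2$ has order two and coefficients vanishing on $Z$. All these objects are linear in $c$ and equivariant under rotations. If $k_0$ is large, their coefficients are $O(|E|_0)$ in $C^7$.

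Let $G=(L_0+M(1-\partial_\theta^2))^{-1}$ and $S=YG$. The operator $G$ gains two derivatives and commutes with $L_0$ and $T$. From $M\partial_\theta^2G=(L_0+M)G-I$ we get
\begin{equation}\label{L0S}
L_0S=-c+S_1,\qquad S_1=(Y+b+c)GL_0+(E_2+E_1+Mc)G .
\end{equation}
Consequently,
\[
(T+E)(I+S)=T+S_1+(\Pi+c)S+E'(I+S).
\]

\emph{Step 2.} Let $f$ be smooth with finitely many frequencies, and put $\psi=T^{-1}f$. We have $\|L_0\psi\|\le\|f\|$ and, by \eqref{base},
\[
\|G\psi\|_{H^1}\le C\|\psi\|_{H^{-1}}\le C\|\Lambda^{-1}\psi\|\le C\|f\| .
\]
The coefficients of $E_2$ and $E'$ vanish on $Z$, so they are bounded by $C|E|_0\,d^6$. Since $G\psi=T^{-1}Gf$, estimate \eqref{base} also gives $\|E_2G\psi\|\le C|E|_0\|f\|$. Therefore
\[
\|S\psi\|+\|S_1\psi\|\le C|E|_0\|f\| .
\]
By \eqref{L0S} and the bound for $\|d^3\psi\|$ in \eqref{base}, also $\|d^3L_0S\psi\|\le C|E|_0\|f\|$. Applying \eqref{weight} with $s=3$ to $(I+S)\psi$, we find $\|E'(I+S)\psi\|\le C|E|_0\|f\|$. By density,
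\[
(T+E)(I+S)T^{-1}=I+\cR\quad\mbox{on }L^2,\qquad\|\cR\|\le C|E|_0 .
\]
So, for small $|E|_0$, the distribution $\phi=(I+S)T^{-1}(I+\cR)^{-1}f$ solves $(T+E)\phi=f$.

\emph{Step 3.} The operator $\cR$ is the sum of a linear and a quadratic function of $(e,c)$, and Step~2 bounds each of them. Conjugating $\cR$ by a rotation amounts to rotating $(e,c)$, which preserves \eqref{Econd}. By Leibniz's rule and interpolation, the $j$-fold commutator of $\cR$ with $\partial_\theta$ thus has norm at most $C_j|E|_j$ on $L^2$. The same bound holds for $S:H^{-1}\to L^2$. Induction on $k$ and interpolation give
\[
\|\Lambda^k(I+\cR)^{-1}f\|\le C_k\big(\|f\|_{H^k}+|E|_k\|f\|\big).
\]
Combining this with \eqref{base},
\begin{equation}\label{ang}
\|\Lambda^k\phi\|\le C_k\big(\|f\|_{H^{k+1}}+|E|_{k+1}\|f\|\big).
\end{equation}
Finally, $\phi$ solves the uniformly elliptic equation
\[
(L_0+E+M\Lambda^2)\phi=f-\Pi\phi+M\Lambda^2\phi .
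\]
Differentiating this equation in $\theta$ and bootstrapping from \eqref{ang} shows that $\phi$ is smooth. An expansion in spherical harmonics gives, for every $\varepsilon>0$,
\[
\|\Lambda^2\phi\|_{H^k}\le\varepsilon\|\phi\|_{H^{k+2}}+C_{k,\varepsilon}\|\Lambda^{k+2}\phi\| .
\]
The standard tame elliptic estimate and \eqref{ang} now yield \eqref{tame}. Being symmetric and onto $C^\infty(\Sp)$, the operator $T+E$ is also injective.
\end{proof}

\section{Isometric embeddings via tuned belts}\label{s3}

Let $P\subset\R^{2N}$ be an open ball, and let $X_p$ be a smooth family of admissible surfaces with $N$ belts, defined near $\bar P$. We call the family \emph{tunable} if $p$ is the list of the pairs $(\sigma,v)$ of the belts of $X_p$, and $X_p$ is nonresonant for almost every $p$. By Section~\ref{s22}, $X_p$ is then tuned for almost every $p$.

\begin{theorem}\label{t2}
Every tunable family has properties (i) and (ii) of Theorem~\ref{main}.
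\end{theorem}

We use the Nash--Moser theorem with quadratic error, in the following form~\cite[Part III, Theorem 3.3.1]{Ham}. \emph{Let $\cA(w,h)$ be a smooth tame map between tame spaces, with $\cA(w_0,0)=0$. Suppose that near $(w_0,0)$ there are smooth tame maps $\mathcal V(w,h)f$, linear in $f$, and $\mathcal Q(w,h)\{f_1,f_2\}$, bilinear in $(f_1,f_2)$, such that}
\[
D_w\cA\,\mathcal Vf=f+\mathcal Q\{\cA,f\}.
\]
\emph{Then there is a smooth tame map $h\mapsto w(h)$, defined near $0$, with $w(0)=w_0$ and $\cA(w(h),h)=0$.}

\subsection{Solving with prescribed tuning}

Put $\rho_p=|X_p|^2/2$. We use the bands and coordinates of one fixed member of the family. Choose diffeomorphisms $\Phi_p$ of $\Sp$, smooth in $p$ and commuting with rotations, which pull back the coordinates $(y,\theta)$ of $X_p$ to these fixed ones.

The unknown is
\[
w=(\rho,\Xi,\lambda,\mu)\in C^\infty(\Sp)\times C^\infty(Z;\R^2)\times P\times\R^3 .
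\]
Set $\Phi=\Phi_p\circ(\mathrm{id}+\Ext\Xi)$. Normalize $L(\rho,g_\lambda+h)$ by $\Phi$, and let $\alpha,\beta,V$ be the coefficients in \eqref{normal}. With $\kappa$ and $v$ determined by $p$, define $\cA(w;p,h)$ by its five components
\begin{gather*}
\cA_1=F(\rho,g_\lambda+h)-\mu\cdot X_p\,dA,\qquad \cA_2=(\alpha-\kappa,\beta)|_Z,\qquad\cA_3=[V]-v,\\
\cA_4=\int(\rho-\rho_\lambda)X_p\,dA,\qquad\cA_5=[\Xi^2].
\end{gather*}
This map is smooth and tame in all its arguments, whether or not $X_p$ is tuned. For $w_p=(\rho_p,0,p,0)$ we have
\begin{equation}\label{trivial}
\cA(w_p;p,0)=0\quad\mbox{for every }p .
\end{equation}

\begin{proof}[Proof of property (i)]
Fix $p$ such that $X_p$ is tuned, and let $L_0$ be the normalization of $L(\rho_p,g_p)$ by $\Phi_p$. We define an operator $\cT=\cT(w,h)$ by making two changes in $D_w\cA$.

First, in \eqref{normal} we subtract $\Ext\cA_2$ from $(\alpha,\beta)$ and $\cA_3\Ext1$ from $V$. The resulting operator has the form $L_0+E$, where $E$ satisfies \eqref{Econd} and vanishes at $(w_p,0)$. Let $\tilde L$ and $\tilde\Pi$ be the operators obtained from $L_0+E$ and $\Pi$ by undoing the normalization. In the first component we replace $L$ by $\tilde L$.

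Second, a variation $\dot\Xi$ changes $\Phi^*a$ on $Z$ by its Lie derivative along $Y=(I+D\Xi)^{-1}\dot\Xi$. The resulting variation of $(\alpha,\beta)$ is linear in $Y$ and polynomial in $(\alpha,\beta)$ and their first derivatives. By \eqref{lie}, it equals $\cK Y$ when $(\alpha,\beta)=(\kappa,0)$. In the second component we replace it by $\cK Y$.

Both changes are linear in $(\cA_2,\cA_3)$, with smooth tame coefficients. Thus
\begin{equation}\label{quad}
D_w\cA\,\dot w=\cT\dot w+\mathcal Q_0\{\cA,\dot w\},
\end{equation}
with $\mathcal Q_0$ bilinear, smooth and tame.

We claim that $\cT$ has a smooth tame inverse near $(w_p,0)$. The last three components of $\cA$ take values in a space of dimension $2N+3$, which we identify with the space of the $(\dot\lambda,\dot\mu)$. Consider the triangular operator
\[
\cT_0\dot w=\Big((\tilde L+\tilde\Pi)\dot\rho,\ \ \cK Y+([Y^2],0)+D_\rho\cA_2\,\dot\rho,\ \ \dot\lambda,\ \ \dot\mu\Big).
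\]
By Proposition~\ref{p2} and Lemma~\ref{l2}, it has a tame inverse, which is continuous by the resolvent identity and hence smooth tame. The difference $\cT-\cT_0$ is a finite sum of rank one operators, each smooth and tame in $(w,h)$. Inverting $\cT$ therefore reduces to inverting a square matrix which depends smoothly on $(w,h)$. It suffices to check that $\cT$ is injective at $(w_p,0)$, where it equals $D_w\cA$.

Suppose that $D_w\cA\,\dot w=0$ there. Write $\dot\lambda=(\dot\sigma,\dot v)$, and let $\rho'$ be the derivative of $\rho_\lambda$ in the direction $\dot\lambda$. Since $F(\rho_\lambda,g_\lambda)=0$ for all $\lambda$, the first component gives
\[
L(\dot\rho-\rho')=\dot\mu\cdot X_p\,dA .
\]
Pairing with the coordinates of $X_p$, which lie in $\ker L$, gives $\dot\mu=0$. Nonresonance and the fourth component then give $\dot\rho=\rho'$.

Let $\Xi'$ be the derivative of $\Phi_p^{-1}\circ\Phi_\lambda|_Z$ in the direction $\dot\lambda$. It has no $\theta$ component. Normalizing $L(\rho_\lambda,g_\lambda)$ by $\Phi_\lambda$ produces \eqref{L0} with the parameters $\lambda$. Hence the derivatives of $\cA_2$ and $\cA_3$ in the direction $(\rho',\Xi',\dot\lambda,0)$ are $(2\sigma\dot\sigma(y^2-1),0)$ and $\dot v$. The second component of $D_w\cA\,\dot w=0$ thus reads
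\[
\cK(\dot\Xi-\Xi')=-(2\sigma\dot\sigma(y^2-1),0).
\]
Since $[y^2-1]\neq0$, Lemma~\ref{l2} and the fifth component give $\dot\sigma=0$ and $\dot\Xi=\Xi'$. The third component now gives $\dot v=0$. So $\dot\lambda=0$, and $\dot w=0$. The claim is proved.

By \eqref{quad}, Hamilton's theorem applies with $\mathcal V=\cT^{-1}$. We obtain solutions $w(p,h)$ of $\cA(w;p,h)=0$, smooth in $h$, with $w(p,0)=w_p$. Let $\lambda(p,h)$ be the third component of $w(p,h)$. By Lemma~\ref{l1}(b), the metric $g_{\lambda(p,h)}+h$ is embeddable for small $h$.
\end{proof}

\subsection{The measure of the embeddable metrics}

The neighborhood of $0$ on which $w(p,\cdot)$ is defined depends on $p$, and nothing has been proved about the dependence of $w(p,h)$ on $p$. The next lemma is enough to get around this. We denote by $\|\cdot\|_k$ the increasing family of $C^k$ norms.

\begin{lemma}\label{l3}
Let $X_p$ be tuned and let $0<\eta<1$. There is an integer $k$ such that, for $\|h\|_k<1/k$, the solution $w(p,h)$ is defined, $g_{\lambda(p,h)}+h$ is embeddable, and the following holds. If $\cA(w';p',h)=0$ and $\|w'-w(p,h)\|_k+|p'-p|<1/k$, then the third component $\lambda'$ of $w'$ satisfies
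\[
|\lambda'-\lambda(p,h)|\ge(1-\eta)|p'-p| .
\]
\end{lemma}

\begin{proof}
Put $\Delta w=w'-w(p,h)$ and $\Delta p=p'-p$. By \eqref{quad}, we have $D_w\cA=\cT$ at the solution $w(p,h)$. Set $J(h)=-\cT^{-1}D_p\cA$, evaluated at this solution. Apply Taylor's formula to $\cA$, and then the tame inverse $\cT^{-1}$. For a fixed integer $r$, and for $k$ large, this gives
\[
\|\Delta w-J(h)\Delta p\|_0\le C\big(\|\Delta w\|_r^2+|\Delta p|^2\big)\le C\big(\|\Delta w\|_{2r}\|\Delta w\|_0+|\Delta p|^2\big),
\]
with $C$ independent of $k$. For large $k$ we deduce first $\|\Delta w\|_0\le C|\Delta p|$, and then
\[
\|\Delta w-J(h)\Delta p\|_0\le\frac Ck\,|\Delta p| .
\]
Differentiating \eqref{trivial} shows that $J(0)=D_pw_p$, whose third component is the identity. Since $J$ is continuous in $h$, the conclusion follows for $k$ large.
\end{proof}

\begin{proof}[Proof of property (ii)]
The set of embeddable metrics is a continuous image of a Polish space. It is therefore measurable for every Borel measure, and so is the set in (ii).

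Fix $0<\eta<1$ and a sequence $h_i\to0$. Let $\cG_k$ be the set of $p\in P$ for which $X_p$ is tuned and Lemma~\ref{l3} holds with the integer $k$. These sets increase to a set of full measure. Outer measure is continuous along increasing unions, so we can fix $k$ with $|\cG_k|\ge|P|-\eta$.

Choose $\delta_0>0$ such that $|p'-p|\le\delta_0$ implies $\|w_{p'}-w_p\|_k+|p'-p|<1/(2k)$. Then choose $0<\varepsilon<\min\{1/(4k),\eta\delta_0/2\}$. For large $i$, set
\[
\cG_{k,i}=\{p\in\cG_k:\ \|w(p,h_j)-w_p\|_k\le\varepsilon\mbox{ for all }j\ge i\}.
\]
These sets increase to $\cG_k$. For $p,p'\in\cG_{k,i}$ we have
\begin{equation}\label{lip}
|\lambda(p',h_i)-\lambda(p,h_i)|\ge(1-\eta)|p'-p| .
\end{equation}
Indeed, if $|p'-p|\le\delta_0$, this is Lemma~\ref{l3}. Otherwise the left side is at least $|p'-p|-2\varepsilon$.

By \eqref{lip}, the image of $\cG_{k,i}$ under $\lambda(\cdot,h_i)$ has outer measure at least $(1-\eta)^{2N}|\cG_{k,i}|$. Every $\lambda$ in this image belongs to $P$ and makes $g_\lambda+h_i$ embeddable. Hence
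\[
\liminf_{i\to\infty}\big|\{\lambda\in P:\ g_\lambda+h_i\mbox{ is embeddable}\}\big|\ge(1-\eta)^{2N}(|P|-\eta).
\]
Letting $\eta\to0$ completes the proof of Theorem~\ref{t2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}, given Theorem~\ref{main}]
Let $\mathcal E$ be the set in question. Let $\mathbb P$ be a Borel probability measure on the space of tensors, and let $h_0$ be a point of its support. By (ii), there is an open neighborhood $\mathcal U$ of $h_0$ such that, for each $h\in\mathcal U$, we have $g_p+h-h_0\in\mathcal E$ for at least half of the $p\in P$. By Fubini's theorem,
\[
\int_P\mathbb P(\mathcal E-g_p+h_0)\,dp\ge\tfrac12|P|\,\mathbb P(\mathcal U)>0 .
\]
So some translate of $\mathcal E$ has positive measure.
\end{proof}

\section{Constructing tunable families}\label{s4}

Theorem~\ref{main} follows from Theorem~\ref{t2} and the next result.

\begin{proposition}\label{p3}
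Every neighborhood of an admissible surface with $N\geq1$ belts contains a tunable family.
\end{proposition}

\begin{proof}
We perturb the function $R$ in \eqref{XR} by small compactly supported functions. This preserves admissibility. The pair $(\sigma,v)$ of a belt depends only on the restriction of $R$ to that belt.

\emph{Step 1: making $(\sigma,v)$ into coordinates.} In the interior of a belt, set
\[
\omega=\int_{u_-}^u\Big(\frac{-R''}q\Big)^{1/2}du,\qquad\gamma=(-qR'')^{1/2},\qquad s=\frac{d\omega}{dy}=\sigma\sqrt{1-y^2}.
\]
Then $\tau=\gamma/s$ and $\partial_y=s\,\partial_\omega$. It follows from \eqref{L0} that
\[
v=\frac{\sigma^2}2+\frac\sigma\pi\int_0^{\pi\sigma/2}\Big(\frac{(\sqrt\gamma)_{\omega\omega}}{\sqrt\gamma}-\frac{(\sqrt s)_{\omega\omega}}{\sqrt s}\Big)d\omega .
\]
Let $I$ be a compact interval in $(u_-,u_+)$, and consider perturbations supported in its interior. As a function of $\omega$, the function $s$ is determined by $\sigma$. The integral of the first term over either side of $I$, truncated near the end of the belt, is unaffected by the perturbation. Over $I$ we write $(\sqrt\gamma)_{\omega\omega}/\sqrt\gamma=l_{\omega\omega}+l_\omega^2$ with $l=\log\sqrt\gamma$, and the integral of $l_{\omega\omega}$ is also unaffected. Hence, for some function $f$,
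\begin{equation}\label{vJ}
v=\frac\sigma\pi\,\mathcal J+f(\sigma),\qquad\mathcal J=\int_Il_\omega^2\,d\omega=\frac1{16}\int_I\Big(\big(\log(-qR'')\big)'\Big)^2\Big(\frac q{-R''}\Big)^{1/2}du .
\end{equation}

The Euler--Lagrange expression $e_\sigma$ of the functional $\sigma$ in \eqref{sigma} has order four in $R$. The expression $e_{\mathcal J}$ of $\mathcal J$ has order six. Each is affine in the highest derivative, with a nonvanishing coefficient. Take two interior points $u_1\neq u_2$ of $I$. A small change of $R^{(4)}(u_1)$ makes $e_\sigma(u_1)\ne0$. A small change of $R^{(6)}(u_2)$, supported near $u_2$ and preserving the lower derivatives at $u_2$, then makes
\[
e_\sigma(u_1)e_{\mathcal J}(u_2)-e_\sigma(u_2)e_{\mathcal J}(u_1)\ne0 .
\]
After these changes there are two perturbations, supported in $I$, on whose span $(\sigma,\mathcal J)$ are local coordinates. Since $v$ is smooth, so is $f$, and \eqref{vJ} shows that $(\sigma,v)$ are local coordinates too. Doing this in each belt gives a smooth family $R_p$, indexed by a small ball, for which $p$ is the list of the pairs $(\sigma,v)$.

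\emph{Step 2: removing the resonances.} Let $b\ge0$ be a nonzero function in $C_c^\infty(\R)$, supported where $R_p''>0$ for all $p$. Consider $R=R_p+\varepsilon b$ for small $\varepsilon$. This does not change $(\sigma,v)$.

Two smooth solutions of $L\phi=0$ with the same angular factor $e^{in\theta}$ have zero Wronskian, by Green's formula on a polar cap. They are therefore proportional. So at frequencies $0$ and $1$ the kernel is spanned by the coordinates of $X$.

Let $n\ge2$, and suppose that $\phi=\chi(u)\cos(n\theta)/R$ is a nonzero element of $\ker L$. By \eqref{Lrev},
\[
q\chi''=R''\big(u\chi'+(n^2-1)\chi\big).
\]
Differentiating \eqref{Lrev} in $\varepsilon$, and then integrating by parts, we find
\begin{align*}
\int\phi\,(\partial_\varepsilon L)\phi&=\pi\int\Big((b-ub')\chi'^2+(n^2-1)b''\chi^2\Big)du\\
&=2\pi\int b\,\Big(n^2\chi'^2+\frac{R''}q\big(u\chi'+(n^2-1)\chi\big)^2\Big)du>0 .
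\end{align*}
The inequality is strict because $\chi$ and $\chi'$ have no common zero.

At frequency $n$, the operator $L$ agrees with an elliptic operator depending smoothly on $(p,\varepsilon)$. Normalized kernel elements therefore form compact sets, and the set of $(p,\varepsilon)$ with a kernel at frequency $n$ is closed. For fixed $p$ it has no accumulation point. Indeed, suppose that $\varepsilon_i\to\varepsilon_0$ with $\varepsilon_i\neq\varepsilon_0$, and that corresponding kernel elements $\phi_i$ converge to $\phi_0\ne0$. By symmetry,
\[
\int\phi_0\,(L_{\varepsilon_i}-L_{\varepsilon_0})\phi_i=0 .
\]
Dividing by $\varepsilon_i-\varepsilon_0$ and passing to the limit contradicts the inequality above.

Thus, for each $p$, only countably many $\varepsilon$ are resonant. By Fubini's theorem, there are arbitrarily small $\varepsilon$ such that $R_p+\varepsilon b$ is nonresonant for almost every $p$. For such an $\varepsilon$ the family is tunable.
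\end{proof}

\end{document}
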